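\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}

\begin{document}

\title[Serrin domains of arbitrary topology]
{Serrin domains of arbitrary topology in round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A domain $\Omega$ in the unit sphere $S^N$ is a Serrin domain if the problem
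$$
-\Delta u=1\ \text{ in }\Omega,\qquad u=0,\quad \p_\nu u=\mathrm{const}\ \text{ on }\p\Omega
$$
has a solution. We prove that for every finite connected complex $\cK$ and all large $N$
there is a Serrin domain in $S^N$ which has the homotopy groups of $\cK$ in a range of
degrees growing linearly with $N$, and whose boundary has the same property. In particular,
every finitely presented group is the fundamental group of a Serrin domain. The domains
are neighborhoods of singular unions of intersecting great spheres. They are found by a
degree argument in which the dimension is the large parameter.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper deals with the overdetermined torsion problem
\begin{equation}\label{serrin}
-\Delta u=1\quad\text{in }\Omega,\qquad u=0,\quad \p_\nu u=\mathrm{const}\quad\text{on }\p\Omega,
\end{equation}
where $\Omega$ is a smooth domain in the unit sphere $S^N\subset\R^{N+1}$, $\Delta$ is the
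Laplace--Beltrami operator and $\nu$ is the inner unit normal. If \eqref{serrin} can be
solved, $\Omega$ is called a \emph{Serrin domain}. The name refers to the theorem of Serrin
\cite{Se} that balls are the only bounded Serrin domains in $\R^N$. A second proof, based on
a subharmonic function built from $|\nabla u|^2$, is due to Weinberger \cite{We}.

On the sphere, rigidity is known under additional assumptions. A Serrin domain is a geodesic
ball if it lies in a hemisphere \cite{Mo,KP}, or if $N=2$ and it is simply connected
\cite{EM}. On the other hand, isoparametric foliations give further examples \cite{Sh}, such
as the tubes about great subspheres. Fall, Minlend and Weth \cite{FMW} found Serrin domains
which bifurcate from tubes about the equator and are not bounded by geodesic spheres, and
Bisterzo and Sakaguchi \cite{BS} obtained bifurcation from solid Clifford tori in $S^3$. For
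other equations, nontrivial domains in spheres were constructed in \cite{RSW,HKM}. We refer
to \cite{FM} for small Serrin domains in compact manifolds, and to \cite{CFM,HM} for recent
classification results in the plane.

The Serrin domains of $S^N$ just mentioned are all diffeomorphic to isoparametric ones, so
their topology belongs to a very short list. The first question for any classification is
therefore whether \eqref{serrin} restricts the topology of $\Omega$. Our main result shows
that, in large dimension, it imposes no restriction in any fixed range of degrees.

\begin{Theorem}\label{main}
Let $\cK$ be a finite connected simplicial complex. There are $\eps_0>0$ and $N_0$ such that
for every $N\ge N_0$ there exist a smooth Serrin domain $\Omega\subset S^N$ with connected
boundary and a continuous map $f:\Omega\to\cK$ with the following properties.
\begin{itemize}
\item[(i)] $f$ has a right inverse up to homotopy.
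\item[(ii)] $\pi_j(\p\Omega)\cong\pi_j(\Omega)$, and $f_*:\pi_j(\Omega)\to\pi_j(\cK)$ is an
isomorphism, for all $j\le\eps_0N$.
\end{itemize}
\end{Theorem}

Applying this to presentation complexes and to wedges of Moore spaces, and using Whitehead's
theorem, we obtain the following.

\begin{Corollary}
Every finitely presented group is, for all large $N$, the fundamental group of a Serrin domain
in $S^N$ and of its boundary. Any finitely generated abelian groups $A_1,\dots,A_q$ occur, for
all large $N$, as the homology groups $H_1,\dots,H_q$ of a Serrin domain in $S^N$.
\end{Corollary}

To describe the domains we need some notation. Let $k\ge2$, and let $\cF$ be a nonempty family
of $d$-element subsets of $\{1,\dots,k\}$, $d\ge1$. We put
$$
n=N+1,\qquad n_1=\dots=n_k=m:=\Bigl\lfloor\frac n{k+1}\Bigr\rfloor,\qquad n_0=n-km,
$$
and write the points of $\R^n=\R^{n_0}\times\dots\times\R^{n_k}$ as $x=(x_0,\dots,x_k)$.
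\emph{Invariant} will always mean invariant under $O(n_0)\times\dots\times O(n_k)$. Consider
the great spheres $S_I$ and their union $Y$,
$$
S_I=\{x\in S^N: x_i=0\text{ for } i\notin I\},\qquad Y=\bigcup_{I\in\cF}S_I ,
$$
and let $Y_r$ be the open $r$-neighborhood of $Y$. Theorem~\ref{main} will be deduced from
the next result.

\begin{Theorem}\label{tubes}
Let $r\in(0,\frac\pi2)$ be such that
\begin{equation}\label{hyp}
\sin^2r\le\frac1{8(k+1)}\qquad\text{and}\qquad
\mu:=\frac{k+1-d}{d}\cot^2r\ \text{ is not an odd integer.}
\end{equation}
Then for all large $N$ there is a smooth invariant open set $\Omega\subset S^N$ in which
\eqref{serrin} is solvable, and
$$
Y_{r-CN^{-1/3}}\subset\Omega\subset Y_{r+CN^{-1/3}}
$$
with $C$ independent of $N$. The inclusion $Y\subset\Omega$ is a homotopy equivalence, and
$\Omega\setminus Y$ is diffeomorphic to $\p\Omega\times\R$.
\end{Theorem}

We stress that the spheres $S_I$ may intersect in any pattern, and that $r$ stays fixed as
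$N\to\infty$. Thus $\p Y_r$ has edges and corners of arbitrary codimension, and $\Omega$ is
not a smooth perturbation of a known solution. We also point out what is not proved here. We
do not prescribe the homotopy groups in degrees above $\eps_0N$, and we make no claim in low
dimensions.

Serrin domains are often compared with hypersurfaces of constant mean curvature, see
\cite{FMW,dPPW}. In that theory, the closest relatives of Theorem~\ref{tubes} are the thin
tubes about smooth minimal submanifolds of Mahmoudi, Mazzeo and Pacard \cite{MMP}, where
resonant radii must be excluded too. The mechanism here is different. On invariant functions,
the Laplacian contains a drift of size $N$. This drift carries information from the center of
each face of $\p Y_r$ towards the corners, and hardly any in the opposite direction. Near a
corner one expects a V-shaped or pyramidal travelling front. From the theory of such fronts
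\cite{HaMo,Ta} we borrow the idea of using planar pieces as subsolutions and a mollified
pyramid as a supersolution. The use of the dimension as a large parameter is familiar from
black hole physics \cite{Em}. We never construct or linearize a corner profile. Instead we
prove a gradient estimate with constants independent of $N$, which combines the methods of
Bernstein and Weinberger.

The paper is organized as follows. In Section~\ref{sec2} we round off the corners of $Y_r$,
construct a barrier, and deform \eqref{serrin} into a problem with an explicit solution. The
barrier fails near the centers of the faces, because the straight tubes are unstable. In
Section~\ref{sec3} we therefore study the linearization at a straight tube. As in \cite{FMW}
it is an operator of Dirichlet-to-Neumann type, and \eqref{hyp} gives it a uniform spectral
gap. Section~\ref{sec4} contains the a priori estimates, and in Section~\ref{sec5} we prove
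the theorems. Two standard tools are recalled in the appendix.

\section{The approximate solution and the deformed problem}\label{sec2}

We fix $k,\cF,r$ as in Theorem~\ref{tubes} and always assume that $n$ is large. The positive
constants $c,C,c_0,\dots$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$. A function
depending on $n$ is \emph{uniformly smooth} if each of its derivatives is bounded
independently of $n$. We set
$$
s_0=\sin^2r,\quad y_i=|x_i|^2,\quad \beta_i=\frac{n_i}n,\quad z_i=y_i-\beta_i,\quad
b=1-\frac{dm}n,\quad \delta=n^{-1/2}.
$$
Then $\beta_i\to\frac1{k+1}$ and $b\to b_\infty:=\frac{k+1-d}{k+1}\in[8s_0,1)$. For functions
$h,\tilde h$ of $y=(y_0,\dots,y_k)$ one computes, with $\p_i=\p/\p y_i$ and
$Z=\sum_iz_i\p_i$,
\begin{align}
\nabla h\cdot\nabla\tilde h&=4\sum_iy_i\,\p_ih\,\p_i\tilde h-4\sum_{i,j}y_iy_j\,\p_ih\,\p_j\tilde h,
\label{grad}\\
\Delta h&=-2n\,Zh+4\sum_iy_i\,\p_i^2h-4\sum_{i,j}y_iy_j\,\p_i\p_jh. \label{lap}
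\end{align}
The function $s_I=\sum_{i\notin I}y_i=\sin^2\operatorname{dist}(\cdot,S_I)$ satisfies
$|\nabla s_I|^2=4s_I(1-s_I)$ and $Zs_I=s_I-b$.

We begin with the straight tubes. Let $F$ be the solution, regular at $s=0$, of
\begin{equation}\label{ode}
4s(1-s)F''+2n(b-s)F'=-2n,\qquad F(s_0)=0 .
\end{equation}
The Taylor coefficients $g_j$ of $-F'$ at $0$ satisfy $g_0=1/b$ and
$g_{j+1}/g_j=\frac{2j+n}{2j+2+nb}\le 1/b$. By dominated convergence,
\begin{equation}\label{Flim}
F'(s)\to-\frac1{b_\infty-s}\qquad\text{on $[-s_0,4s_0]$, with all derivatives.}
\end{equation}
Hence $\Phi(F(s))=4s(1-s)F'(s)^2$ defines a uniformly smooth function $\Phi$. We fix a
constant $L\ge\sup|\Phi'|$ and put $c_*=\Phi(0)^{1/2}$, which has a positive limit. The
functions $u_I=F(s_I)$ satisfy
$$
\Delta u_I=-2n,\qquad |\nabla u_I|^2=\Phi(u_I).
$$
We shall find $U$ and $\Omega$ with $\Delta U=-2n$ in $\Omega$ and $U=0$, $|\nabla U|=c_*$ on
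$\p\Omega$. Then $u=U/(2n)$ solves \eqref{serrin}.

Next we choose a vector field transversal to all faces. Let $\zeta$ be a smooth function with
values in $[0,1]$, equal to $1$ on $[0,4s_0]$ and to $0$ on $[\frac1{k+1},1]$. Regarding the
$x_i$ as vectors in $\R^n$, we put
$$
\lambda=1-\sum_i\zeta(y_i)y_i\ \ge\frac1{k+1},\qquad X=-\sum_i\zeta(y_i)x_i+(1-\lambda)x .
$$
This is a smooth invariant vector field on $S^N$, and
\begin{equation}\label{Xs}
Xs_I=-2\lambda s_I\qquad\text{wherever }s_I\le4s_0 .
\end{equation}
It is a sum of $k+1$ linear fields with coefficients that are fixed smooth functions of $y$.
Therefore
\begin{equation}\label{Xb}
|X|\le C,\qquad |\nabla_vX|\le C|v|,\qquad |\nabla X|^2\le Cn,\qquad
|\operatorname{tr}\nabla^2X|\le Cn ,
\end{equation}
where norms of tensors are Hilbert--Schmidt norms. We denote the flow of $X$ by $\Xi_t$.

To round off the corners, let $\vartheta$ be a smooth even probability density supported in
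$[-1,1]$. Define the regularized minimum
$$
M(t)=\int_{\R^\cF}\min_{I\in\cF}(t_I+\delta h_I)\prod_I\vartheta(h_I)\,dh ,\qquad t\in\R^\cF .
$$
Its derivatives of order $j\ge1$ are $O(\delta^{1-j})$. We set
$$
\sigma=M((s_I)_I),\qquad \pi_I=(\p_IM)((s_J)_J),\qquad U_0=F(\sigma),\qquad
\cN=\{\sigma\le2s_0\},
$$
and from now on we work in $\cN$. We have $|\sigma-\min_Is_I|\le\delta$, $\pi_I\ge0$ and
$\sum\pi_I=1$. We call $I$ \emph{active} at a point if $s_I\le\min_Js_J+2\delta$ there.
Locally, $M$ does not depend on the inactive variables. If $I$ is the only active index, then
$\sigma=s_I$ nearby. The \emph{corner set} $\cC\subset\cN$ consists of the points where at
least two indices are active. Finally, a function is called \emph{tame} if it is a uniformly
smooth function of $y$, $\sigma$ and the $\pi_I$.

\begin{Lemma}\label{approx}
\begin{itemize}
\item[(i)] If $h$ is tame, then $|h|+|Xh|+|Zh|\le C$ and $|\Delta h|\le Cn$.
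\item[(ii)] The errors $e:=\Delta U_0+2n$ and $\theta:=\Phi(U_0)-|\nabla U_0|^2$ vanish outside
$\cC$. Moreover, $\theta$ is tame and
$$
\theta\ge-C\delta,\qquad |e|\le C\sqrt n,\qquad |\nabla e|\le Cn .
$$
\item[(iii)] There is $c_0>0$ such that $XU_0\ge4c_0$ in the shell $\{s_0/2\le\sigma\le2s_0\}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For active $J$ we have $|s_J-\sigma|\le3\delta$. Hence
\begin{equation}\label{Zsig}
Z\sigma=\sigma-b+O(\delta),\qquad X\sigma=-2\lambda\sigma+O(\delta),
\end{equation}
which gives (iii). Since $\sum_J\p_J\p_IM=0$, both $Z\pi_I$ and $X\pi_I$ are bounded multiples
of $\sum_J(s_J-\sigma)\,\p_J\p_IM$, and this sum is bounded. The second $y$-derivatives of a
tame function are $O(\delta^{-2})=O(n)$. So (i) follows from \eqref{lap}.

We have $\theta=F'(\sigma)^2(4\sigma(1-\sigma)-|\nabla\sigma|^2)$, which is tame by
\eqref{grad}. By convexity,
$|\nabla\sigma|^2\le\sum\pi_I|\nabla s_I|^2=4\sigma(1-\sigma)+O(\delta)$, so
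$\theta\ge-C\delta$. Further, $\Delta\sigma=2n(b-\sigma)+O(n\delta+\delta^{-1})$, and
\eqref{ode} yields $|e|\le C\sqrt n$. Finally $\p_i(ZU_0)=Z\p_iU_0+\p_iU_0$ is bounded because
$\p_iU_0$ is tame, and the third $y$-derivatives of $U_0$ are $O(n)$. Thus $|\nabla e|\le Cn$
by \eqref{lap}.
\end{proof}

We turn to the barrier. With $\kappa=1+b_\infty\in(2b_\infty,2)$ we define
$$
\mathsf E(y,s)=(b-s)^{-\kappa}\Bigl(\sum_i\frac{z_i^2}{\beta_i}-\frac{(b-s)^2}{b(1-b)}\Bigr),
\qquad E_I=\mathsf E(y,s_I),\qquad E=\mathsf E(y,\sigma).
$$
Expanding the squares shows that $(b-s_I)^\kappa E_I=V_I'+V_I''$, where
\begin{equation}\label{V}
V_I'=\sum_{i\in I}\frac1{\beta_i}\Bigl(y_i-\frac{1-s_I}d\Bigr)^2,\qquad
V_I''=\sum_{i\notin I}\frac1{\beta_i}\Bigl(y_i-\frac{\beta_is_I}b\Bigr)^2 .
\end{equation}
Suppose that $s_I,s_J\le4s_0$ with $J\ne I$, and pick $i\in I\setminus J$. Then $y_i\le4s_0$,
so $\frac{1-s_I}d-y_i\ge\frac1{2k}$ by \eqref{hyp}. Thus there is $c_1>0$ such that
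\begin{equation}\label{sep}
E_I\ge2c_1\qquad\text{wherever $s_I\le4s_0$ and $s_J\le4s_0$ for some $J\neq I$.}
\end{equation}
In particular $E\ge c_1$ on $\cC$. At every other point of $\cN$ we have $E=E_I\ge0$, where
$I$ is the active index.

\begin{Lemma}\label{barrier}
There are constants $p\ge k+4$ and $A,B,K\ge1$ such that the function
$$
\psi=\Psi+An^{-p}U_0,\qquad\text{where }\ \Psi=(E+1/n)^p,
$$
has the following properties.
\begin{itemize}
\item[(i)] In $\{U_0\ge-n^{-1/4}\}$ we have $c\Psi\le\psi\le C\Psi$, $\ |\nabla\psi|^2\le C\psi$
and $\Delta\psi\le-cn\psi$.
\item[(ii)] In $\{|U_0|\le n^{-1/4},\ E\ge K/n\}$ we have
$2\nabla U_0\cdot\nabla\psi\le(B|\theta|-L-2)\psi$.
\end{itemize}
The same holds for $\psi_I=(E_I+1/n)^p+An^{-p}u_I$, with $u_I,E_I,0$ in place of
$U_0,E,\theta$.
\end{Lemma}

\begin{proof}
In this proof $c$ and $C$ do not depend on $p$. The function $\mathsf E$ is homogeneous of
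degree $2-\kappa$ in $(z,b-s)$. So $ZE=(2-\kappa)E$ outside $\cC$, and by \eqref{Zsig} the same
holds on $\cC$ up to $O(\delta)$. As $E\ge c_1$ on $\cC$, \eqref{lap} and \eqref{V} give
$\Delta E\le-cnE+C$ and $|\nabla E|^2\le CE$. Consequently
$$
\Delta\Psi\le\frac{p\,\Psi}{E+1/n}\,(-cnE+Cp)\le-\frac{cp}2\,n\Psi+C_p\,n^{1-p}.
$$
The last step follows by considering separately the cases where $nE$ is larger or smaller than
a large multiple of $p$. Since $\Delta U_0\le-n$, we get (i) for $A\ge C_p$.

By \eqref{grad}, $\nabla s_I\cdot\nabla V_I'=-8s_IV_I'$ and
$\nabla s_I\cdot\nabla V_I''=8(1-s_I)V_I''$. For $s_0/2\le s_I\le2s_0$ it follows that
$$
\nabla s_I\cdot\nabla E_I\ge4s_I\Bigl(\kappa\,\frac{1-s_I}{b-s_I}-2\Bigr)E_I\ge cE_I ,
$$
because $\kappa>2b_\infty$. On $\cC$, the chain rule gives
$$
\nabla\sigma\cdot\nabla E=\sum_I\pi_I\nabla s_I\cdot\nabla E_I
+\p_s\mathsf E\,\bigl(|\nabla\sigma|^2-4\sigma(1-\sigma)\bigr)+O(\delta).
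$$
Since $F'\le-c$ and $E\ge c_1$ on $\cC$, we obtain
$\nabla U_0\cdot\nabla E\le(C|\theta|-c)E$ in $\{|U_0|\le n^{-1/4}\}$. If also $E\ge K/n$, then
$$
2\nabla U_0\cdot\nabla\psi\le\bigl(Cp|\theta|-cp+CAK^{-p}\bigr)\Psi,\qquad \psi=(1+o(1))\Psi .
$$
We get (ii) by choosing first $p$, then $A$, and then $K$ and $B$ large. The statement on
$\psi_I$ is the special case $\cF=\{I\}$.
\end{proof}

We can now define the deformed problem. Fix a constant $\Lambda\ge2B\sup|\theta|$ and a smooth
cutoff $\chi=\chi(E)\in[0,1]$ with $\chi=0$ for $E\le c_1/2$ and $\chi=1$ for $E\ge c_1$. For
$\tau\in[0,1]$ we consider
\begin{equation}\label{Ptau}
\left\{\begin{aligned}
\Delta U&=-2n+\tau e&&\text{in }\Omega,\\
U&=0&&\text{on }\p\Omega,\\
|\nabla U|^2&=\gamma_\tau:=c_*^2-\tau\theta-\tau\Lambda\chi U_0\qquad&&\text{on }\p\Omega .
\end{aligned}\right.
\end{equation}
For $\tau=0$ this is the problem we wish to solve. For $\tau=1$ it is solved by $U=U_0$ and
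$\Omega=\{\sigma<s_0\}$. The function $\gamma_\tau$ is tame, uniformly in $\tau$.

By Lemma~\ref{approx}(iii), $\Sigma=\{\sigma=s_0\}$ is a smooth hypersurface, and the flow
lines of $X$ cross the shell monotonically. Fix $\alpha\in(0,1)$, and let
$C^{j,\alpha}_{inv}$ be the space of invariant functions in $C^{j,\alpha}(\Sigma)$. Let $\cU$
be the set of $\vp\in C^{2,\alpha}_{inv}$ whose graph $\{\Xi_{\vp(q)}(q):q\in\Sigma\}$ lies in
the interior of the shell. Let $\Omega_\vp$ be the open set which contains $Y$ and is bounded
by this graph. The first two lines of \eqref{Ptau} have a unique solution $U$ in $\Omega_\vp$,
which is positive and invariant. We define
$$
H:[0,1]\times\cU\to C^{1,\alpha}_{inv},\qquad
H(\tau,\vp)(q)=\bigl(|\nabla U|^2-\gamma_\tau\bigr)\bigl(\Xi_{\vp(q)}(q)\bigr).
$$
Pulling back to a fixed domain, as in \cite[Section 2]{FMW}, shows that $H$ is smooth. At a
zero of $H$, both $\p\Omega_\vp$ and $U$ are smooth, see Lemma~\ref{reg}. Differentiating
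\eqref{Ptau} at such a zero, we find
\begin{equation}\label{lin}
D_\vp H(\tau,\vp)\,\phi=2\nabla U\cdot\nabla v+\phi\,X\bigl(|\nabla U|^2-\gamma_\tau\bigr),
\end{equation}
where $v$ is harmonic in $\Omega_\vp$ and $v=-\phi\,XU$ on $\p\Omega_\vp$. Since $XU>0$ on
$\p\Omega_\vp$, this is the Dirichlet-to-Neumann operator up to nonvanishing factors and a
compact term. It is therefore Fredholm of index zero.

We shall look for zeros of $H$ in the open set
$$
\cO=\bigl\{\vp\in\cU:\ |U_0|<n^{-1/3}\psi\ \text{ and }\ X\cdot\nu>c_0/c_*\ \text{ on }
\p\Omega_\vp\bigr\}.
$$
It contains $\vp=0$, because $|\nabla U_0|\le c_*+o(1)$ on $\Sigma$. For $\vp\in\ov\cO$ we have
$|U_0|\le Cn^{-1/3}$ on $\p\Omega_\vp$. Hence $\ov\cO\subset\cU$, and Lemma~\ref{barrier}(i)
applies in all of $\ov{\Omega_\vp}$.

\section{Spectral properties of the linearization at a straight tube}\label{sec3}

In this section we fix $I\in\cF$ and write $s=s_I$, $u=u_I$. Each level set of $s$ in
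$\{0<s<1\}$ is identified with $S^{n'-1}\times S^{n''-1}$, where $n'=n(1-b)$ and $n''=nb$. In
these coordinates
$$
\Delta=\frac4\rho\,\p_s\bigl(\rho\,s(1-s)\,\p_s\bigr)+\frac{\Delta_{S^{n'-1}}}{1-s}
+\frac{\Delta_{S^{n''-1}}}s,\qquad \rho(s)=s^{n''/2-1}(1-s)^{n'/2-1}.
$$
The linearized boundary operator of the tube $\{s<s_0\}$ is
\begin{equation}\label{robin}
2\nabla u\cdot\nabla v-\Phi'(0)v=8s_0(1-s_0)F'(s_0)\,(\p_sv-\omega v),\qquad
\omega:=\tfrac12\bigl(\log(s(1-s)F'^2)\bigr)'(s_0).
\end{equation}
Let $h_{l,l'}(s)$ be the radial factor of the regular harmonic function whose angular factor is
a product of spherical harmonics of degrees $l$ and $l'$. It solves
\begin{equation}\label{radial}
\frac4\rho\bigl(\rho\,s(1-s)h'\bigr)'=\Bigl(\frac{l(l+n'-2)}{1-s}+\frac{l'(l'+n''-2)}s\Bigr)h ,
\end{equation}
and so it can be taken positive and nondecreasing on $(0,1)$. Invariant functions are even on
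both spheres. Thus only even $l$ and $l'$ will occur.

\begin{Proposition}\label{gap}
If $|s_1-s_0|\le1/n$, then $\bigl|h_{l,l'}'(s_1)/h_{l,l'}(s_1)-\omega\bigr|\ge c$ for all even
$l,l'\ge0$.
\end{Proposition}

\begin{proof}
Write $h_{l,l'}=(1-s)^{l/2}s^{l'/2}\sum_ja_js^j$ with $a_0=1$. Then \eqref{radial} gives
$$
\frac{a_{j+1}}{a_j}=\frac{2j+l+l'}{2(j+1)}\cdot\frac{2j+l+l'+n-2}{2j+2l'+nb}.
$$
For fixed $l,l'$, the last factor tends to $1/b_\infty$, and it is at most $(1+o(1))/b_\infty$
uniformly in $j$. So the series converges to $(1-s/b_\infty)^{-(l+l')/2}$, locally uniformly in
the complex disc $|s|<b_\infty$. Together with \eqref{Flim}, this yields
$$
\frac{h_{l,l'}'(s_1)}{h_{l,l'}(s_1)}-\omega\ \longrightarrow\
\frac{1-b_\infty}{2(1-s_0)(b_\infty-s_0)}\bigl[(l-1)+(l'-1)\mu\bigr],
$$
where $\mu=\frac{b_\infty(1-s_0)}{(1-b_\infty)s_0}>1$ is the number in \eqref{hyp}. The limit
is nonzero for all pairs $(l,0)$ with $l$ even. It is positive for $(0,2)$, and for $(l_0,0)$
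if we fix an even $l_0>\mu+1$. By Sturm comparison in \eqref{radial}, $h_{l,l'}'/h_{l,l'}$ is
nondecreasing in $l$ and in $l'$. This takes care of all pairs with $l'\ge2$ or $l\ge l_0$, and
only finitely many pairs remain.
\end{proof}

We need a local version of this gap. The invariant angular variables are $\xi_i=y_i/(1-s)$ for
$i\in I$ and $\xi_i=y_i/s$ for $i\notin I$. The point $\xi$ ranges over a product of two
simplices, of total dimension $k-1$. Let $\xi^*$ be its value at $y=\beta$, and set
$D=|\xi-\xi^*|$. By \eqref{V}, $D^2$ is comparable to $E_I$ for $s_0/2\le s\le2s_0$. We put
$$
R=n^{-1/2}\log n,\qquad \cB(a)=\{D<a,\ |s-s_0|<a\}.
$$

\begin{Proposition}\label{local}
Fix $K'>0$, and let $|s_1-s_0|\le1/n$. Let $v$ be an invariant harmonic function in
$\cB(2R)\cap\{s\le s_1\}$, smooth up to $\{s=s_1\}$, with $|v|+|\nabla v|\le1$. Assume that
$|\p_sv-\omega v|\le\iota$ on $\{s=s_1\}$. Then
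$$
|v|\le C(\iota+n^{-p})^{2/(k+1)}\qquad\text{on }\{s=s_1,\ D\le K'n^{-1/2}\}.
$$
\end{Proposition}

\begin{proof}
Let $\|\cdot\|$ be the $L^2$ norm for the uniform probability measure on
$S^{n'-1}\times S^{n''-1}$. Under this measure, $\xi$ has a density proportional to
$\prod\xi_i^{n_i/2-1}$. The logarithm of the density has bounded gradient at $\xi^*$. Its
Hessian is at most $-cn$ everywhere, and at least $-Cn$ near $\xi^*$. Hence the density is at
least $cn^{(k-1)/2}$ on $\{D\le(K'+1)n^{-1/2}\}$, and $\{D\ge R\}$ has measure at most
$Ce^{-cnR^2}$.

Let $g$ be the product of $v$ with cutoffs in $D$ and in $s$, chosen so that $g=v$ on
$\{D\le R,\ s\ge s_1-R\}$ and $g$ is supported in $\cB(2R)$. Then $\Delta g$ vanishes on the
first set, $|\Delta g|\le Cn^2$, and $|\p_sg-\omega g|\le\iota$ on $\{s=s_1\}$. Let $\hat g(s)$
be the component of $g(s,\cdot)$ of degrees $(l,l')$, and normalize $h=h_{l,l'}$ by $h(s_1)=1$.
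Green's formula reads
$$
(h'(s_1)-\omega)\,\hat g(s_1)=(\p_s\hat g-\omega\hat g)(s_1)
-\frac1{4s_1(1-s_1)}\int_0^{s_1}\widehat{\Delta g}(s)\,h(s)\frac{\rho(s)}{\rho(s_1)}\,ds .
$$
Here $0<h\le1$, and $\rho(s)/\rho(s_1)\le e^{-cn(s_1-s)}$ on the support of $g$.
Proposition~\ref{gap} and Minkowski's inequality give
$$
\|g(s_1,\cdot)\|\le C\iota+Cn^2\bigl(e^{-cnR^2}+e^{-cnR}\bigr)\le C(\iota+n^{-p}).
$$
Suppose that $|v|=a\in(0,1]$ at a point with $s=s_1$ and $D\le K'n^{-1/2}$. Then $|g|\ge a/2$
on a $\xi$-ball of radius $can^{-1/2}$, and this ball has measure at least $ca^{k-1}$. Thus
$a^{k+1}\le C\|g(s_1,\cdot)\|^2$.
\end{proof}

\section{A priori estimates}\label{sec4}

In the first three results of this section we assume that
$$
\tau\in[0,1],\qquad \vp\in\ov\cO,\qquad H(\tau,\vp)=0,
$$
and we write $\Omega=\Omega_\vp$ and $\gamma=\gamma_\tau$. All constants, and all terms $o(1)$,
are uniform in $(\tau,\vp)$. Since $\theta\ge-C\delta$, we have
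\begin{equation}\label{gam}
\gamma\le c_*^2+o(1)\quad\text{in }\ov\Omega,\qquad
\gamma\ge|\nabla U_0|^2-o(1)\ge c\quad\text{on }\p\Omega .
\end{equation}
We start with the gradient estimate, which is our only source of control at the corners.

\begin{Proposition}\label{gradient}
We have $|\nabla U|\le C$ in $\ov\Omega$, and there is $c_2>0$ such that $XU\ge2c_0$ in
$\ov\Omega\cap\{U_0\le c_2\}$. In particular $X\cdot\nu>c_0/c_*$ on $\p\Omega$.
\end{Proposition}

\begin{proof}
Let $Q=|\nabla U|^2-\gamma$, which vanishes on $\p\Omega$. Bochner's formula and
Lemma~\ref{approx} give
\begin{equation}\label{boch}
\Delta Q=2|\nabla^2U|^2+2(N-1)|\nabla U|^2+2\tau\nabla e\cdot\nabla U-\Delta\gamma
\ge2|\nabla^2U|^2-Cn .
\end{equation}
As $\Delta U\le-n$, the maximum principle yields $Q\le CU$. Moreover $U\le C$, because $U-2U_0$
is subharmonic. Hence
\begin{equation}\label{Qnu}
|\nabla U|\le C\quad\text{in }\ov\Omega,\qquad \p_\nu Q\le C\quad\text{on }\p\Omega .
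\end{equation}

Let $w=XU$. By \eqref{Xb},
$$
\Delta w=2\langle\nabla X,\nabla^2U\rangle+\bigl(\operatorname{tr}\nabla^2X+(N-1)X\bigr)\cdot\nabla U
+\tau Xe\le C\sqrt n\,|\nabla^2U|+Cn .
$$
Put $\eta=c_0/(4c_*^2)$. Combining the last estimate with \eqref{boch}, we get
\begin{equation}\label{wint}
\Delta(w-\eta Q)\le Cn\qquad\text{in }\Omega .
\end{equation}
On $\p\Omega$ we have $\nabla Q=(\p_\nu Q)\nu$ and $|X\gamma|\le C$. Therefore
$$
\nabla U\cdot\nabla w=\tfrac12X|\nabla U|^2+\nabla_{\nabla U}X\cdot\nabla U
=\tfrac12(X\cdot\nu)\,\p_\nu Q+O(1).
$$
The quantity $\frac12X\cdot\nu-\eta|\nabla U|$ is bounded, and it is nonnegative because
$\vp\in\ov\cO$. So \eqref{Qnu} implies
\begin{equation}\label{wbd}
\nabla U\cdot\nabla(w-\eta Q)=\bigl(\tfrac12X\cdot\nu-\eta|\nabla U|\bigr)\p_\nu Q+O(1)\le C
\qquad\text{on }\p\Omega .
\end{equation}

Let $a'$ be the constant in \eqref{wint}. For a constant $a\ge1$ to be chosen, consider
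$$
G=w-\eta Q-aU+(a+a')U_0 .
$$
Then $\Delta G\le a'n-2a'n+C(a+a')\sqrt n<0$. So $G$ attains its minimum at some
$x\in\p\Omega$. There $\nabla U\cdot\nabla G\ge0$, and \eqref{wbd} gives
$(a+a')\nabla U\cdot\nabla U_0\ge a\gamma-C$. In view of \eqref{gam},
$$
|\nabla U-\nabla U_0|^2=\gamma+|\nabla U_0|^2-2\nabla U\cdot\nabla U_0\le\frac Ca+o(1)
\qquad\text{at }x,
$$
with $C$ independent of $a$. We fix $a$ so large that this forces $w(x)\ge XU_0(x)-c_0/2$. As
$Q(x)=U(x)=0$ and $U_0(x)=o(1)$, it follows that $G\ge G(x)\ge3c_0$ in $\ov\Omega$. Using
$Q\ge-\gamma$ and $U\ge0$, we conclude that
$$
w\ge3c_0-\eta\gamma-(a+a')U_0\ge\tfrac52c_0-(a+a')U_0 .
$$
This proves the bound on $XU$. The last claim follows from $w=\sqrt\gamma\,X\cdot\nu$ on
$\p\Omega$ and \eqref{gam}.
\end{proof}

Next we estimate the position of $\p\Omega$. We set
$$
t_\pm=\max\Bigl\{0,\ \max_{\ov\Omega}\frac{\pm(U-U_0)}\psi\Bigr\},\qquad t=\max\{t_+,t_-\}.
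$$
If $t_\pm>0$ is attained at an interior point, then
$\pm(\tau-1)e\le t_\pm\Delta\psi\le-cnt_\pm\psi$ there. So the point lies in $\cC$, where
$\psi\ge c$. This shows that
\begin{equation}\label{interior}
t_\pm\le C(1-\tau)\delta\qquad\text{if $t_\pm$ is attained in $\Omega$.}
\end{equation}
On $\p\Omega$ we have $|U-U_0|=|U_0|\le n^{-1/3}\psi$. Consequently $t\le n^{-1/3}$. Near the
centers of the faces, where Lemma~\ref{barrier}(ii) is not available, we use the spectral gap.

\begin{Lemma}\label{core}
On $\p\Omega\cap\{E\le K/n\}$ we have $|U_0|\le o(1)\,t\,\psi$.
\end{Lemma}

\begin{proof}
We may assume $t>0$. At a point of this set only one index $I$ is active. In the notation of
Section~\ref{sec3}, the point satisfies $D\le K'n^{-1/2}$ for some constant $K'$. In the region
$\{D<4R,\ s_0/2\le s\le2s_0\}$ we have $E_I\le CR^2$. By \eqref{sep}, $U_0=u$ and
$e=\theta=\chi=0$ there. So $v=U-u$ is harmonic in the part of $\Omega$ lying in this region,
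and
$$
|v|\le\eps:=CtR^{2p}\le n^{-p}.
$$
On $\p\Omega$ we have $u=-v$. Thus, in this region, $|s-s_0|\le C_1\eps$ and
\begin{equation}\label{obl}
(\nabla U+\nabla u)\cdot\nabla v=c_*^2-\Phi(-v)\qquad\text{on }\p\Omega .
\end{equation}

In $\cB(4R)$ all $y_i$ are bounded below. We may therefore pass to the $k$-dimensional orbit
space, with the round metric in the coordinates $|x_i|$ and the weight
$\prod|x_i|^{n_i-1}$. Dilate lengths by $n$ about any point, replace $U$ by $nU$, and divide
the weight by its value at that point. Then all data are uniformly smooth on unit balls. By
Proposition~\ref{gradient} and Lemma~\ref{reg}, so are the rescaled $\p\Omega$ and the rescaled
$U$ near it. Now \eqref{obl} is a linear homogeneous boundary condition for $v$ with uniformly
smooth coefficients. It is uniformly oblique, because
$$
\nabla U\cdot(\nabla U+\nabla u)=\tfrac12|\nabla U+\nabla u|^2+o(1)
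\qquad\text{and}\qquad X\cdot(\nabla U+\nabla u)\ge4c_0 .
$$
By the local Schauder estimates \cite[Chapter 6]{GT}, the first and second derivatives of $v$
in the variables $(s,\xi)$ are bounded by $Cn^2\eps$ in $\ov\Omega\cap\cB(3R)$.

In particular $\p_sU<0$ there. So each segment $\{\xi=\mathrm{const},\ s_0/2\le s\le2s_0\}$
with $D<3R$ crosses $\p\Omega$ exactly once. Put $s_1=s_0-2C_1\eps$. Then
$\cB(3R)\cap\{s\le s_1\}\subset\Omega$. By \eqref{obl} and \eqref{robin},
$\p_sv-\omega v=O(n^4\eps^2)$ on $\p\Omega\cap\cB(3R)$. Moving a distance $O(\eps)$ along the
segments, we get the same bound on $\{s=s_1\}$. We apply Proposition~\ref{local} to
$v/(Cn^2\eps)$ with $\iota=Cn^{2-p}$, and move back to $\p\Omega$. This gives
$$
|U_0|=|v|\le C\eps\,n^{2-2(p-2)/(k+1)}\qquad\text{on }\p\Omega\cap\{D\le K'n^{-1/2}\}.
$$
The exponent of $n$ is negative since $p\ge k+4$, and $\eps\le Ct\psi(\log n)^{2p}$. The claim
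follows.
\end{proof}

\begin{Proposition}\label{height}
We have $|U_0|\le o(1)\,n^{-1/3}\psi$ on $\p\Omega$. If $\tau=1$, then $\vp=0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: $t_+\le\max\{C(1-\tau)\delta,\ o(1)t\}$.}
By \eqref{interior} and Lemma~\ref{core}, we may assume that $t_+>0$ is attained at a point
$x\in\p\Omega$ with $E(x)\ge K/n$. The function $W=U_0+t_+\psi$ touches $U$ from above at $x$.
So $|\nabla W|^2\ge\gamma$ and $U_0=-t_+\psi$ there. By Lemma~\ref{barrier},
$$
c_*^2-\tau\theta+\tau\Lambda\chi t_+\psi\le|\nabla W|^2
\le c_*^2+Lt_+\psi-\theta+(B|\theta|-L-2)t_+\psi+Ct_+^2\psi ,
$$
and therefore
$$
(1-\tau)\theta+\bigl(1+\tau\Lambda\chi-B|\theta|\bigr)t_+\psi\le0\qquad\text{at }x.
$$
This forces $\theta(x)\ne0$. Thus $x\in\cC$, $\chi(x)=1$ and $\psi(x)\ge c$. If $\theta(x)>0$,
the left side is positive: for $\tau\ge\frac12$ because $\tau\Lambda\ge B\theta$, and for
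$\tau\le\frac12$ because $t_+=o(1)$. Hence $-C\delta\le\theta(x)<0$, and
$t_+\le C(1-\tau)\delta$.

\emph{Step 2: the case $\tau=1$.}
Suppose that $t_->0$ is attained at $x\in\p\Omega$ with $E(x)\ge K/n$. Then $W=U_0-t_-\psi$
touches $U$ from below, so $\nabla W=a\nu$ at $x$ with $a\le|\nabla U|$. Since $XW>0$ and
$X\cdot\nu>0$, we have $a>0$. Thus $|\nabla W|^2\le\gamma$ at $x$, where $U_0=t_-\psi$. This
gives
$$
c_*^2-\theta+(2-B|\theta|)t_-\psi\le c_*^2-\theta-\Lambda\chi t_-\psi ,
$$
which is impossible because $\Lambda\chi\ge B|\theta|$. Together with \eqref{interior},
Lemma~\ref{core} and Step~1, we get $t\le o(1)t$. So $t=0$, that is, $\vp=0$.

\emph{Step 3: the inner bound for arbitrary $\tau$.}
Here we compare with the straight tubes. For $I\in\cF$ let $t_I\ge0$ be the least number with
$$
u_I-U\le t_I\psi_I\qquad\text{in }\ov\Omega\cap\{s_I\le s_0\}.
$$
At each point of this set there are two possibilities. Either $I$ is the only active index, and
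then $u_I=U_0$, $E_I=E$, $\psi_I=\psi$. Or else $E_I\ge2c_1$ by \eqref{sep}, and then
$\psi_I\ge c$. In both cases $u_I\le U_0+C\delta$. It follows that $t_I\le Cn^{-1/3}$, and that
$\psi_I\ge c$ wherever one of $e,\theta,\chi$ is nonzero.

Assume that $t_I>0$, and let $x$ be a point of equality. Then $u_I(x)>0$. If $x\in\Omega$, then
$-\tau e\le t_I\Delta\psi_I\le-cnt_I\psi_I$ at $x$, and so $t_I\le C\delta$. If $x\in\p\Omega$
and $E_I(x)\le K/n$, then $t_I\le o(1)t$ by Lemma~\ref{core}. In the remaining case we argue as
in Step~2 with $W=u_I-t_I\psi_I$, and obtain
$$
c_*^2+2t_I\psi_I\le|\nabla W|^2\le c_*^2-\tau\theta-\tau\Lambda\chi U_0\qquad\text{at }x.
$$
So $\theta(x)\ne0$ or $\chi(x)\ne0$, whence $\psi_I(x)\ge c$. Since $\theta(x)\ge-C\delta$ and
$U_0(x)\ge-C\delta$, again $t_I\le C\delta$. In all cases $t_I\le o(1)n^{-1/3}$.

Finally let $x\in\p\Omega$, and choose $I$ with $s_I(x)$ minimal. If $x\notin\cC$, then
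$U_0=u_I\le t_I\psi$ at $x$. If $x\in\cC$, then $U_0\le u_I+C\delta\le C(t_I+\delta)\psi$ at
$x$. Step~1 gives the lower bound $U_0\ge-t_+\psi\ge-o(1)n^{-1/3}\psi$, and the proof is
complete.
\end{proof}

The same arguments show that the explicit solution is nondegenerate.

\begin{Proposition}\label{nondeg}
The operator $D_\vp H(1,0)$ is an isomorphism.
\end{Proposition}

\begin{proof}
Its index is zero, so it suffices to prove injectivity. We have
$|\nabla U_0|^2-\gamma_1=\Phi(U_0)-c_*^2+\Lambda\chi U_0$. By \eqref{lin}, a nonzero element of
the kernel gives a nonzero invariant harmonic function $v$ in $\Omega_0=\{\sigma<s_0\}$ with
$$
2\nabla U_0\cdot\nabla v=(\Phi'(0)+\Lambda\chi)\,v\qquad\text{on }\Sigma .
$$
We normalize $v$ so that $|v|\le\psi$ in $\ov{\Omega_0}$ and $v(x)=\psi(x)$ at some point $x$.
Since $\Delta\psi<0$, we have $x\in\Sigma$ and $\nabla U_0\cdot\nabla(v-\psi)\le0$ at $x$. If
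$E(x)\ge K/n$, Lemma~\ref{barrier}(ii) gives $\Phi'(0)+\Lambda\chi\le B|\theta|-L-2$, which is
false.

So $x$ lies in $\{D\le K'n^{-1/2}\}$ for some $I$. In $\ov{\Omega_0}\cap\cB(4R)$ we have
$|v|\le CR^{2p}$, and the boundary condition there is $\p_sv=\omega v$. The Schauder estimates
at scale $1/n$ give $|\nabla v|\le CnR^{2p}$ in $\ov{\Omega_0}\cap\cB(2R)$. By
Proposition~\ref{local} with $\iota=0$,
$$
|v(x)|\le Cn^{1-2p/(k+1)}R^{2p}=o(1)\,\psi(x),
$$
a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{tubes}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{tubes}]
Fix $n$ so large that the results of Section~\ref{sec4} hold, and let $\mathcal Z$ be the set of
zeros of $H$ in $[0,1]\times\ov\cO$. By Propositions~\ref{gradient} and \ref{height},
$\mathcal Z\subset[0,1]\times\cO$. We apply Lemma~\ref{reg} on $S^N$, in coordinates in which
$X$ is a coordinate field. Its hypotheses hold by Proposition~\ref{gradient}, with constants
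that may now depend on $n$. It shows that $\mathcal Z$ is bounded in
$[0,1]\times C^{3}(\Sigma)$, and hence compact. By Propositions~\ref{height} and \ref{nondeg},
$H(1,\cdot)$ has exactly one zero in $\cO$, and this zero is nondegenerate. Lemma~\ref{degree}
now provides $\vp\in\cO$ with $H(0,\vp)=0$.

Thus $u=U/(2n)$ solves \eqref{serrin} in the smooth invariant open set $\Omega=\Omega_\vp$. On
$\p\Omega$ we have $|\min_Is_I-s_0|\le Cn^{-1/3}$, which gives the asserted inclusions.

By \eqref{Xs}, the flow $\Xi_t$ preserves $Y$, and in $\ov\Omega$ it decreases $\min_Is_I$ at
the exponential rate $2\lambda\ge\frac2{k+1}$. Each orbit through $\Omega\setminus Y$ crosses
$\p\Omega$ exactly once, transversally, and then stays in $\Omega$. So $(q,t)\mapsto\Xi_t(q)$
is a diffeomorphism from $\p\Omega\times(0,\infty)$ onto $\Omega\setminus Y$. As $Y$ is a
subcomplex of a triangulation of $S^N$, it has a neighborhood in $\Omega$ which admits a
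deformation retraction $\varrho$ onto $Y$. For large $T$, the set $\Xi_T(\Omega)$ lies in this
neighborhood. Then $\varrho\circ\Xi_T$ is a homotopy inverse of the inclusion $Y\subset\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Enlarging a maximal simplex of $\cK$ by new vertices, which belong to no other maximal simplex,
does not change the homotopy type. We may therefore assume that all maximal simplices have the
same number $d\ge2$ of vertices. Let $\{1,\dots,k\}$ be the vertex set and $\cF$ the family of
maximal simplices. Choose $r$ satisfying \eqref{hyp}, and let $\Omega$ be given by
Theorem~\ref{tubes}.

The topology of arrangements such as $Y$ is well understood \cite{ZZ}, and the little we need
is elementary. Realize $\cK$ in the standard simplex of $\R^k$, and fix unit vectors
$e_i\in\R^{n_i}$. The map $Y\to\cK$, $x\mapsto(y_1,\dots,y_k)$, has the right inverse
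$y\mapsto\sum\sqrt{y_i}\,e_i$, and we use it to regard $\cK$ as a subset of $Y$. Give the unit
sphere of $\R^{n_i}$ the cell structure with the point $e_i$ and one cell of dimension $m-1$.
Each $S_I$ is a join of such spheres, so $Y$ becomes a cell complex. The cells which are joins
of points form $\cK$, and all other cells have dimension at least $m-1$. Hence $Y\to\cK$ induces
isomorphisms on $\pi_j$ for $j\le m-3$. We let $f$ be the composition of this map with a
homotopy inverse $\Omega\to Y$ of the inclusion.

The set $Y$ is a finite union of closed submanifolds of codimension at least $m$. By general
position, the inclusion $\Omega\setminus Y\subset\Omega$ induces isomorphisms on $\pi_j$ for
$j\le m-2$. Moreover, $\Omega\setminus Y$ is homotopy equivalent to $\p\Omega$. In particular
$\Omega$ and $\p\Omega$ are connected. Since $m-3\ge\frac N{2(k+1)}$ for large $N$, the theorem
follows with $\eps_0=\frac1{2(k+1)}$.
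\end{proof}

\section{Appendix}

We record two standard facts in the form in which they were used. The first one rests on the
hodograph transform of Kinderlehrer and Nirenberg \cite{KN}.

\begin{Lemma}\label{reg}
On the unit ball $B_1\subset\R^q$, let a smooth metric $g$, a smooth weight $\rho>0$ and smooth
functions $f$, $\gamma$ be given. Let $\Omega$ be of class $C^{2,\alpha}$ with $0\in\p\Omega$,
and let $U\in C^{2,\alpha}(\ov\Omega\cap B_1)$ solve
$$
\rho^{-1}\operatorname{div}_g(\rho\nabla U)=f,\ \ U>0\quad\text{in }\Omega\cap B_1,\qquad
U=0,\ \ |\nabla U|_g^2=\gamma\quad\text{on }\p\Omega\cap B_1 .
$$
Assume that $|\nabla U|\le C_0$ and $\p_qU\ge1/C_0$ in $\Omega\cap B_1$. Then, in a smaller
ball, $\p\Omega$ is the graph of a smooth function of the first $q-1$ variables, and $U$ is
smooth up to $\p\Omega$. The radius of this ball and the $C^j$ norms of both functions are
controlled by $q$, $j$, $C_0$, positive lower bounds for $g$ and $\rho$, and the norms of
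finitely many derivatives of $g,\rho,f,\gamma$.
\end{Lemma}

\begin{proof}
The assumptions on $\nabla U$ allow us to write $x_q=V(x',U)$ on a half ball of controlled size
in $\{U\ge0\}$, with $|\nabla V|\le C$ and $V_U\ge1/C$. The problem for $U$ is the
Euler--Lagrange system of $\int_\Omega(|\nabla U|_g^2+2fU+\gamma)\rho\,dv_g$. So $V$ is a
critical point, with the natural boundary condition on $\{U=0\}$, of
$$
\int\Bigl(\frac{|(-\nabla'V,1)|_{g^{-1}}^2}{V_U}+(2fU+\gamma)V_U\Bigr)\rho\sqrt{\det g}\;dx'\,dU .
$$
The integrand is uniformly convex in $\nabla V$ on the above range of gradients. Thus $V$ solves
a uniformly elliptic quasilinear equation in divergence form with a conormal boundary condition.
For such problems a gradient bound implies a local H\"older bound for the gradient up to the
boundary \cite[Chapter 10]{LU}. Smoothness and the higher bounds follow from Schauder theory.
\end{proof}

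The second fact is the homotopy invariance of Smale's degree modulo two \cite{Sm}.

\begin{Lemma}\label{degree}
Let $\cO$ be an open subset of a Banach space, and let $H$ be a smooth map from $[0,1]\times\cO$
to a Banach space. Assume that $H^{-1}(0)$ is compact, and that $D_\vp H$ is Fredholm of index
zero at each of its points. If $H(1,\cdot)$ has exactly one zero, and $D_\vp H$ is invertible
there, then $H(0,\cdot)$ has a zero.
\end{Lemma}

\begin{proof}
Fredholm maps are locally proper. So $H^{-1}(0)$ has a closed neighborhood, covered by finitely
many Fredholm charts, on which $H$ is proper. Suppose that $H(0,\cdot)$ has no zero. By the
Sard--Smale theorem, $H$ has arbitrarily small regular values on this neighborhood. The preimage
of a sufficiently small one is a compact one-dimensional manifold with exactly one boundary
point, lying in $\{\tau=1\}$. No such manifold exists.
\end{proof}

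\begin{thebibliography}{99}

\bibitem{BS} A. Bisterzo and S. Sakaguchi, \emph{Non-isoparametric Serrin domains of
$\mathbb S^3$ with connected toric boundary}, arXiv:2511.16531.

\bibitem{CFM} A. Cerezo, I. Fern\'andez and P. Mira, \emph{On the classification of Serrin
planar domains}, arXiv:2601.09649.

\bibitem{dPPW} M. del Pino, F. Pacard and J. Wei, \emph{Serrin's overdetermined problem and
constant mean curvature surfaces}, Duke Math. J. 164 (2015), 2643--2722.

\bibitem{Em} R. Emparan, T. Shiromizu, R. Suzuki, K. Tanabe and T. Tanaka, \emph{Effective
theory of black holes in the $1/D$ expansion}, J. High Energy Phys. 06 (2015), 159.

\bibitem{EM} J. M. Espinar and L. Mazet, \emph{Characterization of $f$-extremal disks},
J. Differential Equations 266 (2019), 2052--2077.

\bibitem{FM} M. M. Fall and I. A. Minlend, \emph{Serrin's over-determined problem on Riemannian
manifolds}, Adv. Calc. Var. 8 (2015), 371--400.

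\bibitem{FMW} M. M. Fall, I. A. Minlend and T. Weth, \emph{Serrin's overdetermined problem on
the sphere}, Calc. Var. Partial Differential Equations 57 (2018), Paper No. 3; arXiv:1612.03717.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of
second order}, 2nd ed., Springer, 1983.

\bibitem{HaMo} F. Hamel and R. Monneau, \emph{Existence and uniqueness for a free boundary
problem arising in combustion theory}, Interfaces Free Bound. 4 (2002), 167--210.

\bibitem{HM} L. Hauswirth and P. Mira, \emph{All Serrin bands are unduloidal}, arXiv:2610.20581.

\bibitem{HKM} C. Hines, J. Kolesar and P. McGrath, \emph{New homogeneous solutions for the
one-phase free boundary problem}, arXiv:2509.09409.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.

\bibitem{KP} S. Kumaresan and J. Prajapat, \emph{Serrin's result for hyperbolic space and
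sphere}, Duke Math. J. 91 (1998), 17--28.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic
equations}, Academic Press, 1968.

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, \emph{Constant mean curvature hypersurfaces
condensing on a submanifold}, Geom. Funct. Anal. 16 (2006), 924--958.

\bibitem{Mo} R. Molzon, \emph{Symmetry and overdetermined boundary value problems}, Forum Math.
3 (1991), 143--156.

\bibitem{RSW} D. Ruiz, P. Sicbaldi and J. Wu, \emph{Overdetermined elliptic problems in
nontrivial contractible domains of the sphere}, J. Math. Pures Appl. 180 (2023), 151--187.

\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Rational Mech.
Anal. 43 (1971), 304--318.

\bibitem{Sh} V. E. Shklover, \emph{Schiffer problem and isoparametric hypersurfaces}, Rev. Mat.
Iberoamericana 16 (2000), 529--569.

\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math.
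87 (1965), 861--866.

\bibitem{Ta} M. Taniguchi, \emph{Traveling fronts of pyramidal shapes in the Allen--Cahn
equations}, SIAM J. Math. Anal. 39 (2007), 319--344.

\bibitem{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational
Mech. Anal. 43 (1971), 319--320.

\bibitem{ZZ} G. M. Ziegler and R. T. \v Zivaljevi\'c, \emph{Homotopy types of subspace
arrangements via diagrams of spaces}, Math. Ann. 295 (1993), 527--548.

\end{thebibliography}

\end{document}
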